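# Polynomial vector fields with superexponentially many periodic orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Artin and Mazur proved that the number of isolated periodic points of a Nash self-map of a compact manifold grows at most exponentially, and asked about the analogue for vector fields. We show that the exponential bound fails for flows. We construct a polynomial vector field that has, in a fixed ball and for arbitrarily large $T$, more than $\exp(T(\log T)^{1/5})$ hyperbolic periodic orbits of period at most $T$. Nash vector fields with this property exist on every compact Nash manifold of dimension at least 119.

## 1. Introduction

### The problem and previous results

"Nash" means real analytic and semialgebraic. Artin and Mazur [AM] proved that a Nash self-map of a compact Nash manifold has at most $C^n$ isolated points of period $n$. They deduced that at most exponential growth is dense among $C^r$ maps, and they raised the corresponding problem for vector fields. See also Arnold [Ar] for growth questions of this kind. We answer the algebraic form of the problem.

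> **Question.** Let $X$ be a Nash vector field on a compact manifold, or a polynomial vector field in a ball. Is the number of isolated periodic orbits of period at most $T$ bounded by $e^{CT}$, for some $C=C(X)$?

Bézout's theorem does not apply, because the return maps of a polynomial flow are usually transcendental. The known results fall into three groups.

* **Exponential bounds under dynamical hypotheses.** These hold for Axiom A flows (Meyer [Me], Shub [Sh]), for expansive flows (Bowen–Walters [BW]), and for an open dense set of star flows (Morales–Rego–Wen [MRW], 2026).
* **Arbitrarily fast growth in infinite-dimensional classes.** This occurs for smooth maps (Kaloshin [Ka], Berger [Be]) and real-analytic maps (Asaoka [As]). These constructions use infinitely many independent perturbations, which polynomials of fixed degree do not allow.
* **Bounds for a single trajectory.** Novikov and Yakovenko [NY] bound the intersections of a trajectory of a polynomial field with an algebraic hypersurface. This does not control fixed points of return maps.

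To my knowledge, no polynomial or Nash vector field with faster than exponential growth on a compact set was known.

### Results

A periodic orbit is *hyperbolic* if the derivative of its return map has no eigenvalue of modulus 1. Such an orbit is isolated. Let $\operatorname{Per}_T(X)$ be the number of hyperbolic periodic orbits of least period at most $T$. For a field on $\mathbb R^n$, we count only orbits contained in the unit ball.

**Theorem 1.** There are polynomial vector fields $X_0,\dots,X_9$ on $\mathbb R^{119}$, with rational coefficients, such that for all $\alpha$ in a dense $G_\delta$ subset of $\mathbb R^9$ the field $X=X_0+\sum_j\alpha_jX_j$ satisfies
$$
\limsup_{T\to\infty}\frac{\log \operatorname{Per}_T(X)}{T(\log T)^{c}}=\infty\qquad\text{for every }c<\tfrac14. \tag{1}
$$

**Corollary 2.** Property (1) holds for:

1. some Nash vector field on each compact Nash manifold $\mathcal M\subset\mathbb R^m$ of dimension $n\ge119$;
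2. some polynomial vector field tangent to $S^n$, for each $n\ge119$;
3. some quadratic vector field on a Euclidean space.

So the answer to the Question is negative, even if only hyperbolic orbits are counted. The dimension is not optimized. The theorem concerns real coefficients, and it does not decide the separate question of whether at most exponential growth is dense among $C^r$ vector fields.

### Method

Bournez and Pouly [BP], building on Bank [Ba], constructed a universal polynomial ODE. Their key idea is to store an infinite list of instructions in widely separated blocks of digits of a few real constants. A fixed equation reads the instructions as fractional parts of large multiples of these constants. In Section 6 we make *periodic orbits* do the reading. One vector field can then imitate infinitely many members of a finite-dimensional family, each as accurately as we wish and at no cost in period.

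It remains to find a family whose members have very many orbits.

* The average of a product of two theta functions, over an orbit of period about $H$, is a power series supported on the solutions of a Pell equation. We arrange that consecutive exponents have ratio at least $e^{cH}$ (Section 3). For lacunary Hadamard products of this kind, compare Lipshitz–Rubel [LR].
* One further fixed function erases the first $k$ terms without increasing the period, provided $H$ is large in terms of $k$ (Sections 2 and 4). It stores a finite table in a pattern of quadratic residues, by an argument in the style of Graham–Spencer [GS].
* The resulting zero, of order at least $e^{ckH}$, splits into that many hyperbolic orbits (Section 5).

### Notation and classical facts

Write $\mathbb N=\{0,1,\dots\}$, $e_\lambda(s)=e^{i\lambda s}$, $\langle f\rangle=\frac1{2\pi}\int_0^{2\pi}f\,ds$, and $\theta(w)=\sum_{h\in\mathbb Z}w^{h^2}$. We use Bertrand's postulate, the prime number theorem for arithmetic progressions, and the following two results.

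**Weil's bound** [LN, Theorem 5.41]. If $\chi$ is the Legendre symbol modulo an odd prime $M$, and $f\in\mathbb F_M[t]$ is monic and squarefree of degree $d\ge1$, then $|\sum_t\chi(f(t))|\le(d-1)\sqrt M$.

**Halphen's equations** [Ha]. Put $\theta_2=2w^{1/4}\sum_{h\ge0}w^{h(h+1)}$, $\theta_3=\theta(w)$ and $\theta_4=\theta(-w)$. The functions $\psi_j=w\theta_j'/\theta_j$ are holomorphic in $|w|<1$ and satisfy
$$
w\frac{d}{dw}(\psi_j+\psi_l)=4\psi_j\psi_l\qquad(j\ne l).
$$

## 2. A power series containing every integer polynomial

**Lemma 3.** Let $L\ge1$, let $M>16^L$ be prime, and let $d_0,\dots,d_{L-1}\in\{0,1\}$. There is an integer $t_0\in[-M,0)$ such that, for each $0\le t<L$, the congruence $h^2\equiv t_0+t \pmod M$ has exactly $2d_t$ solutions.

*Proof.* Expanding the product and using Weil's bound gives
$$
\sum_{t_0\bmod M}\ \prod_{t<L}\bigl(1+(2d_t-1)\chi(t_0+t)\bigr)\ \ge\ M-2^LL\sqrt M\ >\ 2^LL,
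$$
because $\sqrt M>4^L\ge2^{L+1}L$. The residues $t_0$ for which some $t_0+t$ vanishes contribute at most $2^LL$. Hence some other residue gives a nonzero product. For that residue, $\chi(t_0+t)=2d_t-1$ for all $t$. ∎

Define the fixed series
$$
U(w_1,\dots,w_{10})=e^{w_1}\,\theta(w_4)\prod_{j\ne1,4}\frac1{1-w_j}=\sum_{n\in\mathbb N^{10}}U_nw^n .
$$
Thus $U_n=\#\{h\in\mathbb Z:h^2=n_4\}/n_1!$.

Let $P=\sum c_{jl}\xi^j\eta^l\in\mathbb Z[\xi,\eta]$. Choose integers $I_1>\deg_\xi P$, $I_2>\deg_\eta P$ and $I_3\ge2$ with $j!\,|c_{jl}|\le2^{I_3-2}$ for all $j,l$. Put
$$
L=I_1I_2I_3,\qquad t(n)=n_1+I_1n_2+I_1I_2n_3 .
$$
Every integer of modulus at most $2^{I_3-2}$ has an expansion in base $-2$ with $I_3$ digits from $\{0,1\}$. So there are $d_0,\dots,d_{L-1}\in\{0,1\}$ with
$$
P(\xi,\eta)=\sum_{0\le n_j<I_j\ (j=1,2,3)}d_{t(n)}\,\frac{\xi^{n_1}}{n_1!}\,\eta^{n_2}(-2)^{n_3}. \tag{2}
$$

Choose a prime $M$ with $16^L<M<2\cdot16^L$, and take $t_0$ from Lemma 3. Set
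$$
(K_1,\dots,K_5)=\bigl(I_1-1,\ I_2-1,\ I_3-1,\ (M-1)^2/4,\ M\bigr),\qquad K=\sum K_j .
$$
Define six affine forms $E=(E_1,\dots,E_6)$ by
$$
E_j(n)=n_j+n_{j+5}-K_j\quad(1\le j\le5),\qquad E_6(n)=t_0+t(n)+Mn_5-n_4 .
$$
Their linear coefficients have modulus at most $M$. Their constant terms have modulus at most $M^2$, and $K\le M^2$. Hence, with $|n|=\sum n_j$,
$$
|E_j(n)|<M^4\qquad\text{whenever }|n|\le K. \tag{3}
$$

**Lemma 4.** Every $n\in\mathbb N^{10}$ with $E(n)=0$ has $|n|=K$, and
$$
\sum_{E(n)=0}U_n\,\xi^{n_1}\eta^{n_2}(-2)^{n_3}=2P(\xi,\eta).
$$

*Proof.* The first five equations give $|n|=K$. They restrict $n_j$ to $[0,K_j]$ for $j\le5$ and determine $n_6,\dots,n_{10}$.

Fix $n_1,n_2,n_3$ and put $t=t(n)$. The last equation requires $n_4\equiv t_0+t\pmod M$ and determines $n_5$. The condition $0\le n_5\le M$ is then automatic, since $-M\le t_0+t<M$ and $0\le n_4\le K_4$.

The sum of $n_1!\,U_n$ over the admissible $n_4$ is therefore the number of integers $|h|\le(M-1)/2$ with $h^2\equiv t_0+t$. This number is $2d_t$. Now use (2). ∎

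## 3. A Pell equation

**Lemma 5.** Let $a,b\in\mathbb N$, and let $p\equiv3\pmod{140}$ be prime. Put
$$
Q(x,y)=7^{2a+1}x^2-5^{2b+1}y^2,\qquad D=7^a5^b,
$$
$$
q=(6+\sqrt{35})^{-D},\qquad \kappa=2\cdot7^{2a+1}p^{-12}.
$$

1. Every nonzero value of $Q$ on $\mathbb Z^2$ has even $p$-adic valuation.
2. The integer solutions of $Q=2p^{12}$ are $(\pm x_m,\pm y_m)$, for $m=1,3,5,\dots$, where $x_m,y_m>0$ and
$$
\kappa x_m^2=q^{-m}(1+q^m)^2. \tag{4}
$$

In particular, $x_1<x_3<\cdots$.

*Proof.* By quadratic reciprocity, $\left(\frac{35}p\right)=\left(\frac{35}3\right)=-1$. So $p\mid Q(x,y)$ forces $p\mid x$ and $p\mid y$. This proves part 1. It also reduces part 2 to solving
$$
7A^2-5B^2=2,\qquad 7^a\mid A,\quad 5^b\mid B,
$$
where $A=7^ax/p^6$ and $B=5^by/p^6$. Neither $A$ nor $B$ can be zero.

Let $\omega=(\sqrt7+\sqrt5)/\sqrt2$. Then $\omega^2=6+\sqrt{35}$ is the fundamental unit of $\mathbb Z[\sqrt{35}]$. If $A,B>0$ satisfy $7A^2-5B^2=2$, then $A\equiv B\pmod 2$, and
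$$
\omega^{-1}\,\frac{A\sqrt7+B\sqrt5}{\sqrt2}=\frac{7A-5B}2+\frac{B-A}2\sqrt{35}
$$
is a unit of norm 1 that is at least 1. Conversely, multiplication by $\omega^2$ takes positive solutions to positive solutions. Thus the positive solutions are given by
$$
(A_m\sqrt7+B_m\sqrt5)/\sqrt2=\omega^m,\qquad m=1,3,5,\dots
$$

The binomial theorem gives
$$
2^{(m-1)/2}A_m=\sum_{j\text{ odd}}\binom mj7^{(j-1)/2}5^{(m-j)/2}.
$$
The term $j=1$ has 7-adic valuation $\operatorname{ord}_7m$. A term with $j\ge3$ has valuation at least
$$
\operatorname{ord}_7m-\operatorname{ord}_7j+(j-1)/2>\operatorname{ord}_7m .
$$
So $\operatorname{ord}_7A_m=\operatorname{ord}_7m$. In the same way, $\operatorname{ord}_5B_m=\operatorname{ord}_5m$.

The divisibility conditions therefore say exactly that $D$ divides the index. Put $x_m=p^6A_{mD}/7^a$ and $y_m=p^6B_{mD}/5^b$. Formula (4) follows from $14A_m^2=(\omega^m+\omega^{-m})^2$. ∎

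## 4. An average with a zero of very high order

Fix a large integer $k$. Apply Section 2 to
$$
P(\xi,\eta)=\prod_{m=1,3,\dots,2k-1}\bigl(\eta^m\xi-(1+\eta^m)^2\bigr).
$$
Its coefficients have modulus at most $5^k$, so we may take
$$
I_1=k+1,\qquad I_2=2k^2+1,\qquad I_3=\lceil k\log_2(5k)\rceil+2 .
$$
Then $\log M=O(k^4\log k)$.

Choose a prime $p\equiv3\pmod{140}$ with $M^4<p<2M^4$, and put $H=H_k=p^{13}$. Thus
$$
H_k\to\infty,\qquad \log H_k=O(k^4\log k). \tag{5}
$$
Take $a,b$ maximal with $7^{2a+1}\le H$ and $5^{2b+1}\le H$, and use the notation of Lemma 5. Maximality gives $D^2>H^2/35^3$, so $D>H/208$. Also $\kappa\le2p\le q^{-1}$. By (4),
$$
N:=x_{2k+1}^2\ \ge\ q^{-2k}\ \ge\ e^{4kD}\ \ge\ e^{kH/52}. \tag{6}
$$

Define integers $\mu_0,\dots,\mu_{10}$ by the identity in $n$
$$
\mu_0+\sum_{j=1}^{10}\mu_jn_j=-2p^{12}+\sum_{j=1}^6p^{2j-1}E_j(n).
$$
Put $\lambda_1=7^{2a+1}$, $\lambda_2=-5^{2b+1}$ and $\lambda_3=\mu_4$. All the $\lambda_r$ and $\mu_j$ have modulus at most $H$. Moreover,
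$$
\mu_1=p+p^{11}>0,\qquad \lambda_3=p^7-p^{11}\ne0 .
$$

For $0<\rho<1$ and small $z,\beta$, define the following functions of $s$:
$$
w_1=\beta\kappa\, e_{\mu_1},\quad w_2=\beta q\,e_{\mu_2},\quad w_3=-2\beta e_{\mu_3},\quad w_j=\beta e_{\mu_j}\ \ (4\le j\le10),
$$
$$
\zeta_1=z\,e_{\lambda_1}\exp(w_1),\qquad \zeta_2=\rho\, e_{\lambda_2},\qquad \zeta_3=w_4 .
$$
Finally, set
$$
G(z,\beta)=\Bigl\langle e_{\mu_0}\,\theta(\zeta_1)\theta(\zeta_2)\theta(\zeta_3)\prod_{j\ne1,4}(1-w_j)^{-1}\Bigr\rangle .
$$

**Proposition 6.** For fixed $\rho$, the function $\beta^{-K}G(z,\beta)$ is holomorphic near $(0,0)$. Its restriction to $\beta=0$ has a zero of order exactly $N$ at $z=0$.

*Proof.* Since $\zeta_1^{x^2}=z^{x^2}e_{\lambda_1x^2}\exp(x^2w_1)$, the integrand equals
$$
\sum_{x,y\in\mathbb Z}z^{x^2}\rho^{y^2}\,e_{Q(x,y)+\mu_0}\;U(x^2w_1,w_2,\dots,w_{10}).
$$
For small $z,\beta$, the full expansion converges absolutely and uniformly in $s$. Averaging gives
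$$
G=\sum U_n\,(\kappa x^2)^{n_1}q^{n_2}(-2)^{n_3}\,\beta^{|n|}z^{x^2}\rho^{y^2},
$$
where the sum is over those $(x,y,n)$ for which
$$
Q(x,y)=2p^{12}-\sum_{j=1}^6p^{2j-1}E_j(n). \tag{7}
$$

Suppose that $|n|\le K$ and $E(n)\neq0$. Let $j$ be the first index with $E_j(n)\ne0$. By (3), $p\nmid E_j(n)$. So the right side of (7) has the odd valuation $2j-1$, and (7) is impossible by Lemma 5.

For $|n|\le K$, equation (7) is therefore equivalent to the two conditions $E(n)=0$ and $Q(x,y)=2p^{12}$. By Lemmas 4 and 5, $G$ has no terms of degree less than $K$ in $\beta$, and the coefficient of $\beta^K$ is
$$
8\sum_{m=1,3,\dots}P(\kappa x_m^2,q)\,\rho^{y_m^2}z^{x_m^2}.
$$
By (4), the roots of $P(\cdot,q)$ are exactly $\kappa x_1^2,\kappa x_3^2,\dots,\kappa x_{2k-1}^2$. The first nonzero term thus has $m=2k+1$. ∎

## 5. From zeros to hyperbolic periodic solutions

Put
$$
\Theta=\bigl(\tfrac14(\psi_3-\psi_4),\ \psi_3+\psi_4,\ \psi_2-\tfrac14,\ \theta-1\bigr).
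$$
Then $\Theta(0)=0$ and $\Theta_1'(0)=1$. Halphen's equations give $w\,\Theta'(w)=R(\Theta(w))$, where
$$
\begin{aligned}
R_1(Y)&=Y_1+4Y_1Y_3, & R_3(Y)&=\tfrac12(Y_2+4Y_2Y_3-Y_2^2+16Y_1^2),\\
R_2(Y)&=Y_2^2-16Y_1^2, & R_4(Y)&=\tfrac12(1+Y_4)(4Y_1+Y_2).
\end{aligned}
$$
The matrix $R'(0)$ is lower triangular, with diagonal $(1,0,0,0)$.

Let $\nu_1=\lambda_1+\mu_1w_1$, $\nu_2=\lambda_2$ and $\nu_3=\lambda_3$, so that $d\zeta_r/ds=i\nu_r\zeta_r$. Let $\Lambda_r=\operatorname{diag}(e_{\lambda_r},1,1,1)$. For complex parameters $\gamma,\varepsilon$, consider the $2\pi$-periodic system
$$
\frac{dY^r}{ds}=i\nu_rR(Y^r)+\Lambda_rC^r,\qquad \frac{dC^r}{ds}=\varepsilon W^r\qquad(r=1,2,3), \tag{8}
$$
with unknowns $Y^r,C^r\in\mathbb C^4$. Here
$$
\begin{aligned}
W^1&=(g-\gamma,\ Y^1_2,\ Y^1_3,\ Y^1_4),\qquad g=e_{\mu_0}\prod_{r=1}^3(1+Y^r_4)\prod_{j\ne1,4}(1-w_j)^{-1},\\
W^2&=\Lambda_2^{-1}Y^2-(\rho,0,0,0),\\
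W^3&=\Lambda_3^{-1}Y^3-(\beta,0,0,0).
\end{aligned}
$$

The number $z$ does not occur in (8). When $\varepsilon=0$, it parametrizes the periodic solutions
$$
Y^r=\Theta(\zeta_r),\qquad C^r=0. \tag{9}
$$
Along these solutions,
$$
\langle\Lambda_1^{-1}Y^1\rangle=(z,0,0,0),\quad \langle W^2\rangle=\langle W^3\rangle=0,\quad\langle g\rangle=G(z,\beta). \tag{10}
$$
For the first identity, note that $\mu_1>0$. Hence $\zeta_1$ equals $ze_{\lambda_1}$ plus terms of frequency greater than $\lambda_1$.

**Lemma 7.** Let $B(s)$ be a continuous matrix function that is uniformly close enough to $i\lambda_rR'(0)$. Then the problem
$$
\xi'=B\xi+\Lambda_rc,\qquad \xi(2\pi)=\xi(0),\qquad\langle\Lambda_r^{-1}\xi\rangle=0,
$$
with $c\in\mathbb C^4$ constant, has only the solution $\xi=0$, $c=0$.

*Proof.* This is a square linear system in $(\xi(0),c)\in\mathbb C^8$, and it depends continuously on $B$. So it suffices to treat $B=i\lambda_rR'(0)$.

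In that case $(e_{-\lambda_r}\xi_1)'=c_1$. Periodicity gives $c_1=0$, and the mean condition gives $\xi_1=0$. By triangularity we then get, successively for $j=2,3,4$, that $\xi_j'=c_j$. Hence $c_j=0$ and $\xi_j=0$. ∎

**Proposition 8.** The parameters $\rho,\beta>0$ and $\gamma,\varepsilon\in\mathbb C$ can be chosen so that (8) has at least $N$ hyperbolic $2\pi$-periodic solutions in the open unit ball of $\mathbb C^{24}$. Moreover, $\beta\kappa,\beta q,\beta,\rho,|\gamma|,|\varepsilon|$ can all be taken less than $1/4$.

*Proof.* **Step 1: choice of $\rho,\beta,\gamma$.** Choose $\rho<1/4$ so small that the following holds whenever $|z|\le\rho$ and $0<\beta\le\rho$: the solution (9) is defined and has norm less than $1/2$, and Lemma 7 applies to the three matrices $B=i\nu_rR'(\Theta(\zeta_r))$.

By Proposition 6 and Rouché's theorem, there is a closed disc about 0, of radius less than $\rho$, such that for all small $\beta>0$ the function $G(\cdot,\beta)$ has $N$ zeros inside it, counted with multiplicity, and none on its boundary. Fix such a $\beta$, small enough for the stated bounds.

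Choose a small $\gamma\ne G(0,\beta)$ that is not a critical value of $G(\cdot,\beta)$ on the disc. Then $G(z,\beta)=\gamma$ has $N$ distinct, simple, nonzero roots there. By (10), they give $N$ distinct solutions (9), each with $\langle W^r\rangle=0$ for $r=1,2,3$.

**Step 2: continuation in $\varepsilon$.** Fix one root $z$. Near the initial point of (9), let $\Pi_\varepsilon$ be the time-$2\pi$ map of (8), and put
$$
\Psi_\varepsilon(Y(0),C(0))=\Bigl(Y(2\pi)-Y(0),\ \int_0^{2\pi}W\,ds\Bigr).
$$
Both maps are holomorphic in the initial point and in $\varepsilon$, and
$$
\Pi_\varepsilon-\mathrm{id}=\operatorname{diag}(I,\varepsilon I)\,\Psi_\varepsilon. \tag{11}
$$

The map $\Psi_0$ vanishes at the initial point of (9). We claim that its derivative there is invertible. A kernel vector gives a periodic solution $(\delta Y,\delta C)$ of the variational equation, with $\delta C$ constant and $\langle\delta W\rangle=0$. By Lemma 7, its components with $r=2,3$ vanish.

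Put $\tau=\langle e_{-\lambda_1}\delta Y^1_1\rangle$. By (10), Lemma 7 also applies to the pair $(\delta Y^1-\tau\,\partial_z\Theta(\zeta_1),\ \delta C^1)$, so this pair vanishes. Then
$$
0=\langle\delta g\rangle=\tau\,\partial_zG(z,\beta).
$$
The root is simple, so $\tau=0$. This proves the claim.

The implicit function theorem gives a fixed point of $\Pi_\varepsilon$ that depends holomorphically on small $\varepsilon$. By (11), none of its multipliers equals 1 when $\varepsilon\neq0$.

**Step 3: hyperbolicity.** We first show that all multipliers equal 1 at $\varepsilon=0$. The derivative of $\Pi_0$ is block triangular, and its $C$-block is the identity. Its $Y^r$-block is the monodromy of
$$
w\,\frac{d\xi}{dw}=R'(\Theta(w))\,\xi
$$
along the loop $\zeta_r$ in the punctured unit disc. Deforming this loop to a small circle, traversed $\lambda_r$ times, preserves the characteristic polynomial. As the radius tends to 0, the monodromy tends to $\exp(2\pi i\lambda_rR'(0))$, which is unipotent.

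By Puiseux's theorem, after a substitution $\varepsilon=\tilde\varepsilon^{\,d}$, all multipliers of all $N$ fixed points are holomorphic in $\tilde\varepsilon$ near 0. Each equals 1 at 0 and differs from 1 elsewhere. So each is nonconstant, and has modulus 1 only on a closed nowhere dense set. Choose a small $\tilde\varepsilon\ne0$ outside these finitely many sets. The $N$ solutions are then hyperbolic, distinct, and contained in the open unit ball. ∎

### The systems (8) lie in one bounded family

List the frequencies as $(\ell_1,\dots,\ell_{13})=(\lambda_1,\lambda_2,\mu_0,\dots,\mu_{10})$. Define $v^*=(v_0^*,\dots,v_{21}^*)$ by
$$
v^*=\Bigl(\frac1H,\ \frac{\ell_1}H,\dots,\frac{\ell_{13}}H,\ \ \beta\kappa,\ \beta q,\ \beta,\ \rho,\ \operatorname{Re}\gamma,\ \operatorname{Im}\gamma,\ \operatorname{Re}\varepsilon,\ \operatorname{Im}\varepsilon\Bigr).
$$
Then $|v_j^*|\le1$ for $j\le13$, and $|v^*_j|<1/4$ for $j\ge14$.

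Write $\mathbf x=(Y,C)\in\mathbb R^{48}$ and use $\Lambda_r^{-1}=\overline{\Lambda_r}$. System (8) takes the form
$$
\frac{d\mathbf x}{ds}=H\,f\bigl(\mathbf x;\ e_{\ell_1}(s),\dots,e_{\ell_{13}}(s);\ v^*\bigr), \tag{12}
$$
where $f(\mathbf x;u;v)$ is a real rational map that **does not depend on $k$**.

In $f$, each $w_j$ is the product of one of $v_{14},v_{15},v_{16},-2v_{16}$ with one coordinate of $u$. The map $f\cdot\prod_{j\ne1,4}|1-w_j|^2$ is polynomial in the real coordinates, with rational coefficients.

## 6. One vector field for infinitely many $k$

We now turn the parameters into state variables. Their required values will be stored in nine real constants, which we index as $\alpha=(\alpha_{14},\dots,\alpha_{22})$.

Take angles $s,\phi_0,\dots,\phi_{22}\in\mathbb R/2\pi\mathbb Z$ and real variables $v_0,\dots,v_{22}$. Put
$$
h_j=\frac{v_{22}^2\sin\phi_j}{5-4\cos s}\qquad(0\le j\le22).
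$$
Define a vector field $Z_\alpha$ by $\dot s=v_0$ and
$$
\begin{aligned}
\dot\phi_0&=1, & \dot v_0&=-v_0^3h_0,\\
\dot\phi_j&=v_j, & \dot v_j&=v_0^2(h_j-v_jh_0) && (1\le j\le13),\\
\dot\phi_j&=\alpha_j-v_0v_j, & \dot v_j&=v_0(\alpha_jh_0-h_j) && (14\le j\le22),
\end{aligned}
\tag{13}
$$
$$
\dot{\mathbf x}=f(\mathbf x;\ e^{i\phi_1},\dots,e^{i\phi_{13}};\ v_0,\dots,v_{21}).
$$
Consider the open set
$$
\mathcal U=\{\,|\mathbf x|<1,\quad |v_j|<2\ \ (j\le13),\quad |v_j|<\tfrac14\ \ (j\ge14)\,\}.
$$
On $\mathcal U$ we have $|w_j|<1/2$, so $Z_\alpha$ is analytic there.

Let $O_k$ be the set of $\alpha$ for which $Z_\alpha$ has at least $e^{kH_k/52}$ hyperbolic periodic orbits in $\mathcal U$ of period less than $7H_k$. Hyperbolic orbits persist under perturbation, so $O_k$ is open.

**Proposition 9.** For all large $k$, every point of $\mathbb R^9$ is within $1/H_k$ of $O_k$ in the maximum norm.

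*Proof.* Take $H,\ell,v^*$ from Section 5. Put $m_0=H$ and $m_j=\ell_j$ for $1\le j\le13$. Let $m_{14},\dots,m_{22}$ be arbitrary integers. For small $\sigma>0$, set
$$
\alpha_j=\frac{m_j+v_j^*}{H}\quad(14\le j\le21),\qquad \alpha_{22}=\frac{m_{22}+\sigma}H .
$$
This point is within $1/(4H)$ of an arbitrary point of $H^{-1}\mathbb Z^9$. So it suffices to show that $\alpha\in O_k$ when $\sigma$ is small.

On $v_0>0$, use $s$ as time and replace $v$ by the coordinates
$$
\Omega_0=\frac1{v_0},\qquad\Omega_j=\frac{v_j}{v_0}\ \ (1\le j\le13),\qquad\Omega_j=\frac{\alpha_j}{v_0}-v_j\ \ (j\ge14).
$$
Direct differentiation turns (13) into
$$
\frac{d\phi_j}{ds}=\Omega_j,\qquad\frac{d\Omega_j}{ds}=h_j\qquad(0\le j\le22).
$$

Substitute $\phi_j=m_js+\varphi_j$ and $\Omega_j=m_j+\sigma J_j$. Then $v_{22}=\sigma(1+\alpha_{22}J_0-J_{22})$, and
$$
\frac{d\varphi_j}{ds}=\sigma J_j,\qquad
\frac{dJ_j}{ds}=\sigma(1+\alpha_{22}J_0-J_{22})^2\,\frac{\sin(m_js+\varphi_j)}{5-4\cos s}.
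$$
Near the origin, the time-$2\pi$ map of this system is $\mathrm{id}+2\pi\sigma V_\sigma$. Here $V_\sigma$ is smooth in $(\varphi,J,\sigma)$, and $V_0$ is the averaged field. Since
$$
\frac1{5-4\cos s}=\frac13\sum_{m\in\mathbb Z}2^{-|m|}e_m(s),
$$
the components of $V_0$ are
$$
J_j\qquad\text{and}\qquad \Bigl(1+\frac{m_{22}}HJ_0-J_{22}\Bigr)^2c_j\sin\varphi_j,\qquad c_j=\tfrac13\,2^{-|m_j|}.
$$

Thus $V_0(0)=0$, and $V_0'(0)$ has the nonzero real eigenvalues $\pm\sqrt{c_j}$. The implicit function theorem gives a fixed point of size $O(\sigma)$. Its multipliers are $1\pm2\pi\sigma\sqrt{c_j}+o(\sigma)$, so it is hyperbolic for small $\sigma>0$.

Along the corresponding periodic solution, uniformly in $s$ as $\sigma\to0$,
$$
\phi_j-m_js\to0,\qquad (v_0,\dots,v_{21})\to v^*,\qquad v_{22}\to0 .
$$
The equation $d\mathbf x/ds=f/v_0$ over this solution therefore converges to (12), together with its $\mathbf x$-derivatives, uniformly on compact sets. For small $\sigma$, all $N$ hyperbolic solutions of Proposition 8 persist.

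The return map of $Z_\alpha$ to $\{s=0\}$ has block triangular derivative, so these solutions give hyperbolic periodic orbits of $Z_\alpha$ in $\mathcal U$. Each orbit meets $\{s=0\}$ exactly once, so the $N$ orbits are distinct. Their period $\int_0^{2\pi}ds/v_0$ tends to $2\pi H<7H$. By (6), $\alpha\in O_k$. ∎

### Proof of Theorem 1

By Proposition 9 and Baire's theorem, the set $\bigcap_{k_0}\bigcup_{k\ge k_0}O_k$ is a dense $G_\delta$. Each of its points belongs to $O_k$ for infinitely many $k$.

To obtain a polynomial field, replace each of the 24 angles $\phi$ by a variable $u\in\mathbb C$, with
$$
\dot u=i\dot\phi\,u+(1-|u|^2)u .
$$
Here $\dot\phi$ stands for its expression in terms of $v$ and $\alpha$. In the other equations, replace $e^{i\phi}$, $\sin\phi$ and $\cos\phi$ by $u$, $\operatorname{Im}u$ and $\operatorname{Re}u$. This gives a rational vector field in dimension $48+23+48=119$.

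The set where all $|u|=1$ is invariant and carries $Z_\alpha$. Along an orbit of period $T$ in this set, the additional multipliers equal $e^{-2T}$. So our orbits remain hyperbolic.

Let $u_*$ be the variable that replaces $s$. Multiply the field by
$$
\Delta=4^8\,(5-4\operatorname{Re}u_*)\prod_{j\ne1,4}|1-w_j|^2 .
$$
The result is polynomial, with rational coefficients apart from its affine dependence on $\alpha$. On $\mathcal U$ we have $\Delta\ge1$. So this time change preserves our orbits and their return maps, and does not increase their periods.

The embedded set $\mathcal U$ lies in the ball of radius 10. Dividing all coordinates by 10 puts it in the unit ball. Call the resulting field $X$.

If $\alpha\in O_k$ and $T_k=7H_k$, then
$$
\log\operatorname{Per}_{T_k}(X)\ge kT_k/364 .
$$
By (5), $k/(\log T_k)^c\to\infty$ for every $c<1/4$. This proves (1). ∎

## 7. Proof of Corollary 2

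**Parts 1 and 2.** Extend $X$ to $\mathbb R^n$ by adding equations $\dot x_j=-x_j$. By projecting onto a tangent space and rescaling, choose an affine map $\Phi:\mathbb R^m\to\mathbb R^n$ that sends an open set $\mathcal V\subset\mathcal M$ diffeomorphically onto the open ball of radius 2.

Let $A_x=d\Phi|_{T_x\mathcal M}$, and let $A_x^*$ be its Euclidean adjoint. With $\operatorname{adj}$ denoting the adjugate matrix, put
$$
\widetilde X(x)=A_x^*\operatorname{adj}(A_xA_x^*)\,X(\Phi(x)).
$$
This is a Nash vector field on all of $\mathcal M$, and
$$
A_x\widetilde X(x)=\det(A_xA_x^*)\,X(\Phi(x)).
$$
The determinant is bounded below by a positive constant on the part of $\mathcal V$ over the closed unit ball. So our orbits lift to hyperbolic orbits, with periods multiplied by at most a constant. Property (1) is preserved.

On the unit sphere, the orthogonal projection onto the tangent space is $I-xx^{\mathsf T}$. Hence $\widetilde X$ is polynomial there.

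**Part 3.** Rescale $X$ so that our orbits lie in $|x|<1/2$, and let $d=\deg X$. Introduce coordinates $y_a$ for the multi-indices with $1\le|a|\le d$, and embed $\mathbb R^{119}$ by $y_a=x^a$. We identify the coordinates of degree one with the $x_j$. The derivative of $x^a$ along $X$ has degree less than $2d$. So $X$ extends to a quadratic field in the variables $y$.

For each $|a|\ge2$, fix a factorization $x^a=x_jx^{a'}$, and put $r_a=y_a-x_jy_{a'}$. Put $r_a=0$ when $|a|=1$. Then $x$ and the $r_a$ with $|a|\ge2$ form global coordinates, and the embedded space is $\{r=0\}$.

Subtract $Cr_a$ from $\dot y_a$, where $C>0$ is a constant. The field remains quadratic and is unchanged on $\{r=0\}$. Its normal variational equation is
$$
\dot r_a=-Cr_a+Cx_jr_{a'}+(B(x)r)_a ,
$$
where $B$ is bounded on the ball and independent of $C$. Since $|x_j|<1/2$, this equation contracts the maximum norm when $C$ is large. All our orbits therefore remain hyperbolic, with the same periods. A final rescaling puts them in the unit ball. ∎
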